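\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.7cm,vmargin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\CC{\mathcal{C}}
\def\one{\mathbf{1}}
\begin{document}

\title[Stationary states of the hard-sphere gas]{Gibbs measures as the only regular stationary states of the infinite hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gibbs postulate predicts that mixtures of Gibbs states are the only regular states of an infinite system of interacting particles that are invariant under translations of space and time. We prove it for hard spheres, in every dimension $d\geq2$ and at every density, in the class of states that have bounded correlation functions and finite Fisher information per unit volume in the velocities. The dynamics is deterministic, and nothing is assumed about the form of the state or the decay of its correlations. We show that such a state satisfies the classical Kubo-Martin-Schwinger (KMS) condition for some vector field, and that this vector field solves the linearized equations of motion. The convexity of the spheres then forces it to be a multiple of the Hamiltonian vector field in a moving frame. The version of the postulate with entropy in place of Fisher information is not settled here.
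\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An infinite gas of interacting particles is expected to forget everything about its initial state except the densities of mass, momentum and energy. The \emph{Gibbs postulate}, also called the Boltzmann hypothesis or macro-ergodicity, is the static form of this expectation. It asserts that a sufficiently regular state which is invariant under space translations and under the time evolution is a mixture of Gibbs states, see \cite{DSS} and \cite[Part I]{Sp}. For want of such a theorem, derivations of the Euler equations at positive density have to assume local equilibrium, see e.g. \cite{PS}. Some regularity is needed. Spheres at rest in arbitrary positions form a stationary state, and so does the periodic repetition of a finite system in equilibrium on a torus.

\medskip

The known cases of the postulate rely on a special form of the state or on a modified dynamics. For a class of smooth pair interactions, Gurevich and Suhov \cite{GS} proved it among Gibbs fields generated by smooth decaying potentials that couple a bounded number of particles at a time. Theirs is the closest earlier result. Genovese and Simonella \cite{GeSi} solved the stationary BBGKY hierarchy assuming that the velocities are Maxwellian. States of finite entropy were classified by Olla, Varadhan and Yau \cite{OVY}, Fritz, Funaki and Lebowitz \cite{FFL} and Liverani and Olla \cite{LO} after the addition of a noise which mixes the velocities, and by Eyink and Spohn \cite{ES} for the ideal gas. The ergodic theorems for finitely many spheres on a torus \cite{Si,SC,Sim} do not address infinite volume states, and the derivation of fluid equations in \cite{DHM} concerns the limit of vanishing volume fraction.

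\medskip

A different description of equilibrium is the \emph{classical KMS condition} of Gallavotti and Verboven \cite{GV}. For particle systems, it was derived from stability and clustering assumptions in \cite{AGGL}, and related to the Gibbs property in \cite{AGGLM}. Ammari and Sohinger \cite{AS} formulated it for an arbitrary vector field. For a state whose density has one derivative in $L^2$, they turned it into a first order differential equation for the density, and solved this equation to show that KMS states of Hamiltonian PDEs are Gibbs measures. Every KMS state is stationary. They do not consider the converse, which for infinite particle systems is the Gibbs postulate.

\medskip

In this article we use their differential form of the KMS condition to prove this converse for hard spheres. We call a state \emph{regular} if its correlation functions are bounded and decay rapidly in the velocities, and if the velocities have finite Fisher information per unit volume (Definition \ref{def.reg}). Our main result (Theorem \ref{thm.main}) is the following.

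\begin{quote}
\emph{In dimension $d\geq 2$, every regular translation invariant stationary state of the infinite hard-sphere gas is a mixture of Gibbs states.}
\end{quote}

\noindent There is no restriction on the density, no clustering hypothesis, and no smoothness hypothesis in the positions. In particular, the theorem covers Gibbs fields generated by potentials of unbounded order and range (Corollary \ref{cor.fields}). To our knowledge, it is the first classification of the stationary states of a deterministic interacting gas with $d\geq2$ in a class defined by regularity alone. The hypothesis available in hydrodynamic limits is finite entropy, which does not imply finite Fisher information. We do not settle the postulate under that hypothesis, and we claim no hydrodynamic limit.

\medskip

We first explain the argument formally. Think of a state $\nu$ as a density $\varrho$ in the variables $(q_i,v_i)$. Integration by parts gives the KMS identity
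\begin{equation}
\label{int.kms}
\int\{F,G\}\,d\nu=\int\langle\nabla F,Y\rangle\,G\,d\nu\,,\qquad Y_i=(\xi_i,\theta_i)=(-\nabla_{v_i}\log\varrho,\nabla_{q_i}\log\varrho)\,.
\end{equation}
Thus every smooth state is a KMS state of \emph{some} vector field $Y$. The Gibbs states correspond to $Y_i=\beta(v_i-u,0)$. If $\nu$ is stationary, then $\log\varrho$ is a first integral, so $Y$ solves the linearized equations along each trajectory. For hard spheres these equations imply
\begin{equation}
\label{int.mono}
\frac{d}{dt}\sum_i\xi_i\cdot\theta_i=\sum_i|\theta_i|^2+\text{non-negative collision terms}\,.
\end{equation}
In a stationary state the left hand side should vanish per unit volume. Then $\theta=0$, which makes the positions uniformly distributed. The collision terms vanish as well, which makes the velocities Maxwellian.

Three obstacles stand between this computation and a proof.
\begin{itemize}
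\item There is no density $\varrho$, and no derivative in the positions is assumed. We work with the conditional law of one or two spheres given all the others, and we obtain $\theta$ from $\xi$ by using the free flight.
\item The sums in \eqref{int.mono} are infinite, and no moment of $\theta$ is known. We use a cut-off which is continuous on the graph of collisions, so that collisions produce no flux terms.
\item The hard core may disconnect the configuration space of a finite region. We show that it can be reconnected by a slight compression of distant spheres.
\end{itemize}

\medskip

Several ingredients are borrowed. The monotonicity \eqref{int.mono} is the basic tool of the theory of dispersing billiards \cite{Si,SC,LW}. Chernov and Sim\'anyi \cite{CS} applied it to the normals of invariant hypersurfaces of finite systems. The cut-off estimate is modelled on Caccioppoli's inequality. Our control of the infinite dynamics follows the cluster method used by Alexander \cite{Al}. Nearly touching spheres are moved rigidly as in the work of Richthammer \cite{Ri}, and the activity is identified by exchanging a particle with a distant hole, in the spirit of Georgii \cite{Ge}.

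\bigskip
\emph{Overview of the article:} Section \ref{sec.frame} defines stationary and regular states. In Section \ref{sec.kms} we construct the vector field $Y$ and prove that it is rigid. Section \ref{sec.gibbs} deduces the main theorem, and Section \ref{sec.ex} gives criteria for regularity. Appendix \ref{app.dyn} contains the estimates on the infinite dynamics, and Appendix \ref{app.geo} contains the geometric lemma.

\section{Stationary states and their main properties}
\label{sec.frame}

\subsection{General framework}
Throughout, $d\geq2$ and $B_R\subset\R^d$ is the open ball of radius $R$ about the origin. The spheres have unit mass and unit diameter. We write $x=(q,v)$ for a position and a velocity.

\bigskip
\emph{States:} Let $\Omega$ be the space of countable sets $\omega\subset\R^d\times\R^d$ whose positions are at mutual distance at least $1$, with the $\sigma$-algebra generated by the counting functions. A \emph{state} is a translation invariant probability measure $\nu$ on $\Omega$. The set accessible to an additional sphere is
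$$
A(\eta)=\{q\in\R^d:\ |q-q'|>1\text{ for all }(q',v')\in\eta\}\,.
$$
The reduced Campbell measure $\CC_k$ on $(\R^{2d})^k\times\Omega$ is defined by
$$
\int F\,d\CC_k=\int\sum_{x}F(x,\omega\setminus x)\,\nu(d\omega)\,,
$$
where $x=(x_1,\dots,x_k)$ runs over the $k$-tuples of distinct points of $\omega$. By the hard core condition, $\CC_k$ is finite on sets where $q_1,\dots,q_k$ are bounded. The density of its $x$-marginal is the correlation function $\rho_k$. Let $m_k$ be the $\eta$-marginal of the finite measure $e^{-|x|}\CC_k$. Disintegration gives Radon measures $\kappa^k_\eta$ such that
$$
\CC_k(dx,d\eta)=\kappa^k_\eta(dx)\,m_k(d\eta)\,.
$$
Up to normalization, $\kappa^k_\eta$ is the conditional law of $k$ spheres given all the others.

\bigskip
\emph{Gibbs states:} Let $M_{\beta,u}(v)=(\beta/2\pi)^{d/2}e^{-\beta|v-u|^2/2}$. A state $\nu$ is a \emph{Gibbs state} with activity $z\geq0$, inverse temperature $\beta>0$ and mean velocity $u\in\R^d$ if
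\begin{equation}
\label{eq.gnz}
\CC_1(dx,d\eta)=z\,\one_{A(\eta)}(q)\,M_{\beta,u}(v)\,dq\,dv\,\nu(d\eta)\,.
\end{equation}
This is equivalent to the Dobrushin-Lanford-Ruelle equations \cite{Ge,NZ}.

\bigskip
\emph{Dynamics:} A \emph{trajectory} on a closed interval $I$ is a countable family of paths $x_i(t)=(q_i(t),v_i(t))$ with the following properties. The velocity $v_i$ is right continuous and piecewise constant, $q_i$ is a primitive of $v_i$, and $|q_i-q_j|\geq1$ for $i\neq j$. Each sphere touches at most one other sphere at a time, its contact times are locally finite, and its velocity changes only at these times. At a contact, with $e=q_i-q_j$, the velocities at time $t$ are given by
$$
v_i^+=v_i^--(w\cdot e)e\,,\qquad v_j^+=v_j^-+(w\cdot e)e\,,\qquad w=v_i^--v_j^-\,,\qquad w\cdot e<0\,.
$$
Here $v^-$ denotes the left limit. At the left endpoint of $I$, we only require that touching spheres be separating. We write $\omega(t)$ for the configuration at time $t$. Trajectories form a standard Borel space, as configurations marked by paths.

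\begin{defn}[Stationary states]
A state $\nu$ is \emph{stationary} if it is the law of $\omega(0)$ for a random trajectory on $\R$ whose law is invariant under translations of space and time.
\end{defn}

No flow is presupposed in this definition. A trajectory has countably many contact times. Hence, by stationarity and Fubini's theorem, there is almost surely no contact at any given time.

\begin{defn}[Regular states]
\label{def.reg}
A state $\nu$ is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(H1)] The correlation functions exist, and $\rho_k(x)\leq C_{k,m}\prod_{j=1}^k(1+|v_j|)^{-m}$ for all $k,m\geq1$.
\item[(H2)] There is a Borel map $\xi:\R^{2d}\times\Omega\to\R^d$ with $\int_{\{q\in B_R\}}|\xi|^2\,d\CC_1<\infty$ for all $R$, such that
$$
\int\nabla_v\psi(x)\,g(\eta)\,d\CC_1=\int\psi(x)\,g(\eta)\,\xi(x,\eta)\,d\CC_1
$$
for all $\psi\in C_c^\infty(\R^{2d})$ and all bounded Borel functions $g$.
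\end{itemize}
\end{defn}

No bound on the growth of $C_{k,m}$ is required. Condition (H2) says that the law of one velocity, given everything else, has finite mean Fisher information. It holds when the velocity Fisher information of the marginals in large cubes is of the order of the volume (Lemma \ref{lem.fisher}). The map $\xi$ is unique up to null sets, hence covariant under translations. Gibbs states are regular, with $\xi=\beta(v-u)$, and their equilibrium dynamics was constructed in \cite{Al}.

\subsection{Tempered trajectories}
An \emph{$R$-chain} is a sequence of distinct spheres with centres in $B_R$ and consecutive distances at most $1+R^{-1/4}$.

\begin{defn}
A trajectory on $I$ is \emph{tempered} if there are constants $C$ and $n$ such that:
\begin{itemize}
\item[(T1)] $|v_i(t)|\leq C(1+|q_i(t)|+|t|)^{1/8}$ for all $i$ and all $t\in I$;
\item[(T2)] for all integers $R\geq C$ and all $t\in I\cap[-R,R]$, the configuration $\omega(t)$ contains no $R$-chain of $n$ spheres.
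\end{itemize}
\end{defn}

By (T1), only finitely many spheres visit a bounded region of space-time. On a compact interval, temperedness does not depend on the origin of time. It also survives the removal or addition of $k$ paths, provided that the result is a trajectory. For an addition, one replaces $n$ by $(k+1)n$.

The \emph{collision graph} of a trajectory is obtained by taking one copy $\{i\}\times I$ of the time axis for each sphere, and identifying $(i,t)$ with $(j,t)$ whenever $i$ and $j$ collide at time $t$. The length of a path in this graph is the total time that it covers, forwards or backwards. The following proposition is proved in Appendix \ref{app.dyn}. It is the only place where (H1) is used.

\begin{proposition}
\label{prop.temp}
\begin{itemize}
\item[(i)] If a stationary state satisfies \textup{(H1)}, then the associated random trajectory is almost surely tempered.
\item[(ii)] A tempered trajectory on a compact interval is determined by its configuration at either endpoint.
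\item[(iii)] For a tempered trajectory on $\R$ there is $c>0$ such that the following holds for all large integers $R$. Every path in the collision graph from a point $(i,s)$ with $\max(|q_i(s)|,|s|)\leq R$ to a point $(j,t)$ with $\max(|q_j(t)|,|t|)\geq2R$ has length at least $cR^{1/2}$.
\end{itemize}
\end{proposition}

From now on, until the end of Section \ref{sec.gibbs}, $\nu$ is a regular stationary state.

\bigskip
\emph{Isolated subsystems:} For $t\neq0$, let $\Omega_t$ be the set of configurations at time $0$ of the tempered trajectories on the interval between $0$ and $t$. Let $T_t\eta$ be the corresponding configuration at time $t$. By Proposition \ref{prop.temp}(ii), $T_t$ is a bijection from $\Omega_t$ onto $\Omega_{-t}$. These sets and maps are Borel, because an injective Borel map between standard Borel spaces is a Borel isomorphism onto its image \cite[Corollary 15.2]{Ke}.

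For $k\in\{1,2\}$, let $\Phi_t$ be the flow of $k$ spheres in empty space. Let $O^k_t$ be the set of pairs $(x,\eta)\in(\R^{2d})^k\times\Omega_t$ such that:
\begin{itemize}
\item between the times $0$ and $t$, the spheres issued from $x$ stay at distance greater than $1$ from those issued from $\eta$;
\item if $k=2$, the two spheres issued from $x$ have a non-grazing collision strictly between the times $0$ and $t$.
\end{itemize}
The sections $O^k_t(\eta)$ are open by (T1). The map $\Phi_t$ is a diffeomorphism from $O^k_t(\eta)$ onto $O^k_{-t}(T_t\eta)$. We put $\Psi_t(x,\eta)=(\Phi_tx,T_t\eta)$.

\begin{lemma}
\label{lem.inv}
The map $\Psi_t$ carries $\CC_k|_{O^k_t}$ to $\CC_k|_{O^k_{-t}}$. For $\CC_k$-almost every $(x,\eta)\in O^k_t$, the map $\Phi_t$ carries the restriction of $\kappa^k_\eta$ to $O^k_t(\eta)$ to a positive multiple of the restriction of $\kappa^k_{T_t\eta}$ to $O^k_{-t}(T_t\eta)$.
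\end{lemma}

\begin{proof}
Consider a tempered trajectory and a $k$-tuple $x$ in $\omega(0)$. If these spheres have no contact with the others between the times $0$ and $t$, then deleting them leaves a tempered trajectory on that interval. Conversely, if $(x,\omega(0)\setminus x)\in O^k_t$, then the union of the two separate motions is a tempered trajectory. By Proposition \ref{prop.temp}(ii), it is the given one.

Thus $(x,\omega(0)\setminus x)\in O^k_t$ exactly when the spheres $x$ are isolated from the others during the interval and, for $k=2$, collide in its interior. In that case $\Psi_t$ gives the same spheres and their complement at time $t$. The set $O^k_{-t}$ has the same description in terms of $\omega(t)$. Summing over $x$ and using stationarity proves the first claim.

The map $\Psi_t$ acts on $\eta$ by a bijection which does not involve $x$. The second claim therefore follows from the uniqueness of the disintegration of the finite measure $e^{-|x|}\CC_k|_{O^k_{-t}}$.
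\end{proof}

\section{Stationary states and the KMS condition}
\label{sec.kms}

\subsection{The KMS vector field}
We use the KMS condition in differential form, as in \cite[Section 4]{AS}.

\begin{defn}[KMS states]
Let $Y=(\xi,\theta):\R^{2d}\times\Omega\to\R^{2d}$ be a Borel map. We say that $\nu$ is a \emph{$Y$-KMS state} if, for $m_1$-almost every $\eta$, the map $Y(\cdot,\eta)$ is locally $\kappa^1_\eta$-integrable on $A(\eta)\times\R^d$ and
\begin{equation}
\label{eq.kms}
\nabla_q\kappa^1_\eta=\theta\,\kappa^1_\eta\,,\qquad\nabla_v\kappa^1_\eta=-\xi\,\kappa^1_\eta
\end{equation}
in the sense of distributions on this open set.
\end{defn}

Such a field $Y$ is unique up to $\CC_1$-null sets, and so it is covariant under translations.

\begin{proposition}
\label{prop.kms}
There is a Borel map $\theta$ such that $\nu$ is a $(\xi,\theta)$-KMS state, where $\xi$ is given by \textup{(H2)}. For every $t\neq0$,
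\begin{equation}
\label{eq.theta}
\theta=t^{-1}(\xi\circ\Psi_t-\xi)\qquad\CC_1\text{-almost everywhere on }O^1_t\,.
\end{equation}
\end{proposition}

\begin{proof}
Applying (H2) to a countable dense family of functions $\psi$ gives the second equation in \eqref{eq.kms}. Fix $t\neq0$. We have $\Phi_t(q,v)=(q+tv,v)$. By Lemma \ref{lem.inv}, the equation for $\kappa^1_{T_t\eta}$ pulls back to
$$
(\nabla_v-t\nabla_q)\kappa^1_\eta=-(\xi\circ\Psi_t)\,\kappa^1_\eta\qquad\text{on }O^1_t(\eta)\,.
$$
This holds for almost every $\eta\in\Omega_t$, and is trivial if $\kappa^1_\eta$ vanishes on $O^1_t(\eta)$. Subtracting the second equation in \eqref{eq.kms}, we get
\begin{equation}
\label{eq.gradq}
\nabla_q\kappa^1_\eta=t^{-1}(\xi\circ\Psi_t-\xi)\,\kappa^1_\eta\qquad\text{on }O^1_t(\eta)\,.
\end{equation}

Almost surely, each sphere is free of contacts for a positive time after time $0$. Hence $m_1$-almost every $\eta$ belongs to $\Omega_t$ for all small $t>0$. For such $\eta$, the open sets $O^1_t(\eta)$ increase to $A(\eta)\times\R^d$ as $t\downarrow0$. The left hand side of \eqref{eq.gradq} does not depend on $t$, so the functions $t^{-1}(\xi\circ\Psi_t-\xi)$ agree almost everywhere on the overlaps of their domains. Those with rational $t>0$ define $\theta$, and the same agreement gives \eqref{eq.theta} for every $t\neq0$.
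\end{proof}

\subsection{The linearized dynamics}
Let $(\xi_i,\theta_i)$ be an infinitesimal variation of $(q_i,v_i)$. In free flight it obeys
\begin{equation}
\label{eq.free}
\dot\xi_i=\theta_i\,,\qquad\dot\theta_i=0\,.
\end{equation}
The effect of a collision is classical, and we recall the computation.

\begin{lemma}
\label{lem.coll}
Let the spheres $1$ and $2$ collide, with $e=q_1-q_2$ and incoming relative velocity $w$. Let $r=\xi_1-\xi_2$ and $p=\theta_1-\theta_2$ just before the collision. Let $\mathsf R$ be the reflection in $e^\perp$, and put
$$
\zeta=\zeta(r)=r-\frac{r\cdot e}{w\cdot e}\,w\,.
$$
Then $\xi_1+\xi_2$ and $\theta_1+\theta_2$ are unchanged by the collision, and
\begin{equation}
\label{eq.coll}
r^+=\mathsf Rr\,,\qquad p^+=\mathsf Rp-2(w\cdot\zeta)e-2(w\cdot e)\zeta\,.
\end{equation}
This transformation is symplectic, and it increases $\xi_1\cdot\theta_1+\xi_2\cdot\theta_2$ by $|w\cdot e|\,|\zeta|^2$.
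\end{lemma}

\begin{proof}
The centre of mass moves freely. The collision time varies by $\tau=-(r\cdot e)/(w\cdot e)$, and $e$ varies by $r+\tau w=\zeta$, which is orthogonal to $e$. Differentiating $w^+=w-2(w\cdot e)e$ gives $p^+$, while $r^+=\zeta-\tau w^+=\mathsf Rr$. For a second variation $(\tilde r,\tilde p)$, we find
$$
\tilde r^+\cdot p^+-\tilde r\cdot p=2(w\cdot\zeta)(\tilde r\cdot e)-2(w\cdot e)\,\tilde r\cdot\zeta=-2(w\cdot e)\,\zeta(\tilde r)\cdot\zeta(r)\,.
$$
The right hand side is symmetric in the two variations, so the symplectic form is preserved. The last claim follows from
$$
\xi_1\cdot\theta_1+\xi_2\cdot\theta_2=\tfrac12\,r\cdot p+\tfrac12(\xi_1+\xi_2)\cdot(\theta_1+\theta_2)\,.\qedhere
$$
\end{proof}

\begin{proposition}
\label{prop.jacobi}
Almost surely there are paths $Y_i(t)=(\xi_i(t),\theta_i(t))$, one for each sphere, which satisfy \eqref{eq.free} between the collisions of the sphere $i$ and obey Lemma \ref{lem.coll} at each collision. For each fixed $t$, almost surely
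\begin{equation}
\label{eq.version}
Y_i(t)=Y\big(x_i(t),\omega(t)\setminus x_i(t)\big)\qquad\text{for all }i\,.
\end{equation}
\end{proposition}

\begin{proof}
Put $Y^1=Y$ and $Y^2(x,\eta)=\big(Y(x_1,\eta\cup x_2),Y(x_2,\eta\cup x_1)\big)$. Let $\mathbb J$ act on each sphere by $\mathbb J(a,b)=(-b,a)$. We claim that for $t\neq0$ and almost every $\eta\in\Omega_t$,
\begin{equation}
\label{eq.kmsk}
\nabla\kappa^k_\eta=(\mathbb J^{-1}Y^k)\,\kappa^k_\eta\qquad\text{on }O^k_t(\eta)\,.
\end{equation}
For $k=1$ this is \eqref{eq.kms}. For $k=2$ we use the identity
$$
\int F\,d\CC_2=\int\sum_{x_2\in\eta}F(x_1,x_2,\eta\setminus x_2)\,\CC_1(dx_1,d\eta)\,.
$$
It shows that the fibre of $\CC_2$ over $(x_2,\eta)$ is a multiple of $\kappa^1_{\eta\cup x_2}$. So the derivative in $x_1$ follows from \eqref{eq.kms} and Fubini's theorem, once we know that $Y(x_1,\eta\cup x_2)$ is locally $\kappa^2_\eta$-integrable on $O^2_t(\eta)$.

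To check this, let $K\subset O^2_t(\eta)$ be compact. If $s$ is a small rational number with the sign of $t$, then $(x_1,\eta\cup x_2)\in O^1_s$ for all $x\in K$, and \eqref{eq.theta} applies. The functions $\xi$ and $\one_{O^1_s}\,\xi\circ\Psi_s$ are $\CC_1$-integrable on sets where $x_1$ is bounded, by (H2) and Lemma \ref{lem.inv}. A bounded region contains a bounded number of spheres, so they are also $\CC_2$-integrable on sets where $(x_1,x_2)$ is bounded. This gives the local integrability for almost every $\eta$. The derivative in $x_2$ is treated in the same way, and \eqref{eq.kmsk} is proved.

By Lemma \ref{lem.coll}, $\Phi_t$ is symplectic on $O^k_t(\eta)$, and in particular it preserves volume. Lemma \ref{lem.inv}, equation \eqref{eq.kmsk} and the chain rule give
$$
\mathbb J^{-1}Y^k=(D\Phi_t)^T\,\mathbb J^{-1}\,(Y^k\circ\Psi_t)\,.
$$
Since $D\Phi_t\,\mathbb J\,(D\Phi_t)^T=\mathbb J$, we conclude that
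\begin{equation}
\label{eq.cov}
Y^k\circ\Psi_t=D\Phi_t\,Y^k\qquad\CC_k\text{-almost everywhere on }O^k_t\,.
\end{equation}

Define $Y_i(t)$ by \eqref{eq.version} for rational $t$. By stationarity, almost surely \eqref{eq.cov} holds between any two rational times, for all spheres and pairs to which it applies. The case $k=1$ shows that, on each collision-free interval of the sphere $i$, these values lie on a single solution of \eqref{eq.free}. We extend $Y_i$ by this solution. Each collision lies in an interval with rational endpoints during which the pair is isolated, so the case $k=2$ gives the collision rule. Adding a fixed time to the rational ones gives \eqref{eq.version} at that time.
\end{proof}

\subsection{Rigidity}
We now make \eqref{int.mono} rigorous.\begin{thm}
\label{thm.rigid}
We have $\theta=0$, $\CC_1$-almost everywhere. Moreover, for every $t>0$ and $\CC_2$-almost every $(x,\eta)\in O^2_t$,
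\begin{equation}
\label{eq.par}
\xi(x_1,\eta\cup x_2)-\xi(x_2,\eta\cup x_1)\ \in\ \R\,(v_1-v_2)\,.
\end{equation}
\end{thm}

\begin{proof}
For a bounded Borel set $D\subset\R^d\times\R$, put
$$
\mathcal E(D)=\int\sum_i\one_D(q_i(t),t)\,|\theta_i(t)|^2\,dt+\sum_{\text{collisions in }D}|w\cdot e|\,|\zeta|^2\,,
$$
where a collision is located at its point of contact. This is a non-negative random measure, and its law is invariant under $\Z^{d+1}$. We do not know a priori that it has a finite mean.

Let $R$ be a large integer and let $\ell=cR^{1/2}$ be as in Proposition \ref{prop.temp}(iii). Let $\chi_i(t)=(1-\Delta_i(t)/\ell)_+$, where $\Delta_i(t)$ is the distance in the collision graph from $(i,t)$ to the set $\{(j,s):\max(|q_j(s)|,|s|)\leq R\}$. This cut-off has the following properties:
\begin{itemize}
\item it equals $1$ on that set, and it vanishes when $\max(|q_i(t)|,|t|)\geq2R$;
\item each $\chi_i$ is Lipschitz in $t$, with $|\dot\chi_i|\leq1/\ell$;
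\item $\chi_i(t)=\chi_j(t)$ whenever $i$ and $j$ collide at time $t$.
\end{itemize}
The function $t\mapsto\sum_i\chi_i^2\,\xi_i\cdot\theta_i$ has compact support, and it involves finitely many spheres and collisions. By the third property and Lemma \ref{lem.coll}, its jump at a collision is $\chi^2|w\cdot e||\zeta|^2$. Integrating its derivative and using \eqref{eq.free}, we obtain
$$
\int\sum_i\chi_i^2|\theta_i|^2\,dt+\sum_{\text{collisions}}\chi^2\,|w\cdot e|\,|\zeta|^2=-2\int\sum_i\chi_i\dot\chi_i\,\xi_i\cdot\theta_i\,dt\,.
$$
By the Cauchy-Schwarz inequality, the left hand side is at most $4\int\sum_i\dot\chi_i^2|\xi_i|^2dt$. Therefore, with $D_R=B_{R-1}\times(-R,R)$, almost surely for all large $R$,
\begin{equation}
\label{eq.cacc}
\mathcal E(D_R)\leq\frac{4}{c^2R}\int_{-2R}^{2R}\ \sum_{i:\,q_i(t)\in B_{2R}}|\xi_i(t)|^2\,dt\,.
\end{equation}
By \eqref{eq.version}, (H2) and stationarity, the last integral has expectation $O(R^{d+1})$. Hence $R^{-d-1}\mathcal E(D_R)\to0$ in probability.

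The set $D_R$ contains at least $C^{-1}R^{d+1}$ disjoint lattice translates of $Q=[0,1)^{d+1}$. Averaging over them gives
$$
\E\min\big(\mathcal E(Q),1\big)\leq\E\min\big(CR^{-d-1}\mathcal E(D_R),1\big)\longrightarrow0\,.
$$
So $\mathcal E=0$ almost surely. Each $\theta_i$ is piecewise constant, so it vanishes between collisions, and $\theta=0$ by \eqref{eq.version}. It follows that $\xi_i$ is constant between collisions. Finally, $\zeta=0$ at every collision. This means that $r$ is parallel to $w$, which is \eqref{eq.par}.
\end{proof}

\section{From the KMS condition to Gibbs states}
\label{sec.gibbs}

\subsection{The law of the positions}
Fix an integer $R$, and label the spheres with centres in $B_R$ in a uniformly random order. We condition on their number $N$, on their velocities, and on the configuration outside $B_R$. Let $U\subset(B_R)^N$ be the open set of positions for which all distances, including those to the outside spheres, exceed $1$.

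\begin{lemma}
\label{lem.unif}
Almost surely, the conditional law of the positions has a density which is constant on each connected component of $U$.
\end{lemma}

\begin{proof}
The law is carried by $U$, because there are almost surely no contacts. Let $\psi\in C_c^\infty((B_R)^N)$ and $\varphi\in C_c^\infty(\R^{dN})$. Let $g$ be a bounded function of the outside configuration which vanishes unless $\operatorname{supp}\psi\subset U$. Put
$$
F(x_1,\eta)=g(\eta)\sum\psi(q_1,\dots,q_N)\,\varphi(v_1,\dots,v_N)\,.
$$
The sum is over the labellings $x_2,\dots,x_N$ of the spheres of $\eta$ in $B_R$, and it is empty unless there are $N-1$ of them. Then $F(\cdot,\eta)\in C_c^\infty(A(\eta)\times\R^d)$. By \eqref{eq.kms} and Theorem \ref{thm.rigid}, $\int\nabla_qF\,d\CC_1=0$. Since $g$ and $\varphi$ are arbitrary, the conditional expectation of $\nabla_{q_1}\psi$ vanishes when $\operatorname{supp}\psi\subset U$. The same holds for the other labels. Letting $\psi$ range over a countable family, we see that the conditional law has zero distributional gradient on $U$.
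\end{proof}

At high density $U$ need not be connected. The next lemma, proved in Appendix \ref{app.geo}, shows that this does not matter when $R$ may be enlarged. An \emph{admissible motion in $B_R$} is a continuous motion of the centres lying in $B_R$ which keeps them in $B_R$, leaves the other centres fixed, and keeps all distances greater than $1$.

\begin{lemma}
\label{lem.geo}
Let $\eta$ be a configuration without contacts. Assume that, for some $n$ and all large integers $R$, it contains no $R$-chain of $n$ spheres.
\begin{itemize}
\item[(i)] If no centre is at the origin, then for all large $R$ there is an admissible motion in $B_R$ which removes all centres from $B_6$.
\item[(ii)] If $q,q'\in A(\eta)$, then for all large $R$ there is an admissible motion in $B_R$ of $\eta$ and an additional centre, which takes this centre from $q$ to $q'$ and returns every centre of $\eta$ to its initial position.
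\end{itemize}
\end{lemma}

By Proposition \ref{prop.temp}(i), the hypothesis holds for $\nu$-almost every configuration. It is inherited by subconfigurations.

Let $Q_k=[-k,k)^d$. By the ergodic theorem, the limits
$$
\phi(\omega)=\lim_k\frac{|A(\omega)\cap Q_k|}{|Q_k|}\,,\qquad\sigma_\omega=\lim_k\frac1{|Q_k|}\sum_{(q,v)\in\omega,\ q\in Q_k}\delta_v
$$
exist almost surely, the second one in the vague topology. We set them equal to zero where they do not exist. The measure $\sigma_\omega$ is finite. Both limits are unchanged by translations, and by the addition or removal of finitely many spheres.

\begin{proposition}
\label{prop.gnz}
Almost surely, $\omega$ has a ball of radius $5$ free of centres, and $\phi(\omega)>0$. With $\pi_\eta=\sigma_\eta/\phi(\eta)$,
\begin{equation}
\label{eq.gnzpi}
\CC_1(dx,d\eta)=\one_{A(\eta)}(q)\,dq\,\pi_\eta(dv)\,\nu(d\eta)\,.
\end{equation}
\end{proposition}

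\begin{proof}
\emph{Existence of holes.} Let $Z$ be the event that the set of points $y$ for which $y+B_5$ is free of centres has asymptotic density zero. This event is translation invariant, and it is determined by the configuration outside any ball. By the ergodic theorem, the event that $Z$ occurs and $B_5$ is free of centres has probability zero. So on $Z$, for every $R$, the conditional probability that $B_5$ is free vanishes almost surely.

On the other hand, the density in Lemma \ref{lem.unif} is almost surely positive on the component of the actual positions. For large $R$, by Lemma \ref{lem.geo}(i), this component contains an open set on which $B_5$ is free. Hence $\nu(Z)=0$, which proves the first two assertions.

\medskip
\emph{Exchange of a sphere and a hole.} We claim that the measure
$$
P(dq,dq',dv,d\eta)=\one_{A(\eta)}(q')\,dq'\,\CC_1(dq,dv,d\eta)
$$
is symmetric in $q$ and $q'$. Let $G_R$ be the set where $q,q'\in B_R\cap A(\eta)$ and there is a motion in $B_R$ as in Lemma \ref{lem.geo}(ii). These sets are symmetric and increasing in $R$. They are Borel, since connectedness in an open set can be tested on countably many polygonal paths. By Lemma \ref{lem.geo}(ii), their union has full $P$-measure.

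Restrict $P$ to $q,q'\in B_R$, and condition as in Lemma \ref{lem.unif}. Write $\mathbf q$ for the other positions in $B_R$. The resulting measure has a density of the form
$$
f(q,\mathbf q)\,\one_U(q,\mathbf q)\,\one_U(q',\mathbf q)\,,
$$
where $f$ is constant on the components of $U$. On $G_R$ we have $f(q,\mathbf q)=f(q',\mathbf q)$. So $P$ is symmetric on each $G_R$, and the claim follows.

\medskip
\emph{Sending the hole to infinity.} Let $g\in C_c(\R^d)$. Let $F(q,\eta)$ be bounded, with bounded support in $q$, and depending only on the part of $\eta$ in a bounded region. We apply the symmetry of $P$ to $F(q,\eta)g(v)\one_{Q_k}(q')/|Q_k|$ and obtain
$$
\int F(q,\eta)\,g(v)\,\frac{|A(\eta)\cap Q_k|}{|Q_k|}\,d\CC_1=\E\,\frac1{|Q_k|}\sum_{x\in\omega,\ q\in Q_k}g(v)\int_{A(\omega\setminus x)}F(q',\omega\setminus x)\,dq'\,.
$$
For all but a bounded number of spheres $x$, the last integral equals $\int_{A(\omega)}F(q',\omega)\,dq'$. Dominated convergence gives
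$$
\int F(q,\eta)\,g(v)\,\phi(\eta)\,d\CC_1=\E\Big[\int g\,d\sigma_\omega\int_{A(\omega)}F(q',\omega)\,dq'\Big]\,.
$$
Such functions determine the measures, so $\phi(\eta)\,\CC_1(dx,d\eta)=\one_{A(\eta)}(q)\,dq\,\sigma_\eta(dv)\,\nu(d\eta)$. Since $\phi$ is unchanged by the removal of a sphere, it is positive $\CC_1$-almost everywhere, and we may divide by it.
\end{proof}

\subsection{The law of the velocities}
It remains to identify $\pi_\eta$.

\begin{thm}
\label{thm.main}
Let $d\geq2$ and let $\nu$ be a regular stationary state of the hard-sphere gas. Then there are translation invariant Borel functions $z\geq0$, $\beta>0$ and $u\in\R^d$ on $\Omega$ such that the conditional law of $\nu$ given $(z,\beta,u)$ is almost surely a Gibbs state with these parameters. In particular, $\nu$ is a mixture of Gibbs states.
\end{thm}

\begin{proof}
Insert \eqref{eq.gnzpi} in (H2). For $\nu$-almost every $\eta$ and almost every $q$ in the non-empty open set $A(\eta)$, we get
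$$
\nabla\pi_\eta=-\xi(q,\cdot,\eta)\,\pi_\eta\,.
$$
A measure whose distributional gradient is a measure has a density. Hence $\pi_\eta=f_\eta\,dv$ with $f_\eta\in W^{1,1}_{\rm loc}$, and
$$
\xi(x,\eta)=\xi_\eta(v):=-\nabla f_\eta(v)/f_\eta(v)\qquad\CC_1\text{-almost everywhere}\,.
$$
We take the versions of $f_\eta$ and $\nabla f_\eta$ given by Lebesgue differentiation. They are jointly measurable and depend on $\eta$ only through $\pi_\eta$. Thus they are unchanged by the addition of a sphere. Applying \eqref{eq.gnzpi} twice gives
$$
\CC_2(dx,d\eta)=\one_{A(\eta)}(q_2)\,\one_{A(\eta\cup x_2)}(q_1)\,f_\eta(v_1)f_\eta(v_2)\,dx_1\,dx_2\,\nu(d\eta)\,.
$$

For $\nu$-almost every $\eta$, we have $\eta\in\Omega_t$ for all $t>0$, and $\eta$ has a free ball of radius $5$. Given $v_1\neq v_2$, choose a small rational $t>0$, and place two spheres with these velocities near the middle of the ball so that they collide head-on at time $t/2$. The resulting point lies in the open set $O^2_t(\eta)$. So this set contains a set of positions $(q_1,q_2)$ of positive measure for the given velocities. By \eqref{eq.par} and Fubini's theorem, for $\nu$-almost every $\eta$,
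\begin{equation}
\label{eq.par2}
\xi_\eta(v_1)-\xi_\eta(v_2)=\lambda(v_1,v_2)\,(v_1-v_2)\qquad\text{for almost all }v_1,v_2\in\{f_\eta>0\}\,,
\end{equation}
with a scalar $\lambda(v_1,v_2)$.

We conclude as one does for the equilibria of the Landau equation. Assume that $\pi_\eta\neq0$. Adding three instances of \eqref{eq.par2} gives, for almost every triple in $\{f_\eta>0\}$,
$$
\lambda(v_1,v_2)(v_1-v_2)+\lambda(v_2,v_3)(v_2-v_3)+\lambda(v_3,v_1)(v_3-v_1)=0\,.
$$
Since $d\geq2$, almost every triple is non-collinear, and then the three coefficients are equal. Fixing a suitable pair $(v_1,v_2)$, we find $\beta\in\R$ and $a\in\R^d$ such that $\xi_\eta(v)=\beta v-a$ almost everywhere on $\{f_\eta>0\}$. Therefore
$$
\nabla f_\eta+(\beta v-a)f_\eta=0\qquad\text{on }\R^d\,.
$$
It follows that $f_\eta\,e^{\beta|v|^2/2-a\cdot v}$ has zero gradient and is constant. Since $\pi_\eta$ is finite and non-zero, $\beta>0$ and $f_\eta=zM_{\beta,u}$ for some $z>0$ and $u\in\R^d$. If $\pi_\eta=0$, we take $(z,\beta,u)=(0,1,0)$.

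The parameters are determined by the mass, mean and variance of $\pi_\eta$. So they are Borel, translation invariant, and unchanged by the removal of a sphere. Multiply \eqref{eq.gnzpi} by an arbitrary bounded function of $(z,\beta,u)$ and test it on a countable determining family. This shows that almost every conditional law satisfies \eqref{eq.gnz}. These laws are translation invariant, because the parameters are.
\end{proof}

\begin{remark}
The theorem fails for $d=1$. There $\zeta$ vanishes identically, and hard rods have stationary states with non-Maxwellian velocity distributions.
\end{remark}

\section{Examples of regular states}
\label{sec.ex}

\subsection{Finite Fisher information per unit volume}
Let $p_{k,N}(x_1,\dots,x_N)/N!$ be the density of the event that $Q_k$ contains exactly the spheres $x_1,\dots,x_N$. Put
$$
I_k=\sum_{N\geq1}\frac1{N!}\int\sum_{i=1}^N\frac{|\nabla_{v_i}p_{k,N}|^2}{p_{k,N}}\,dx\,,
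$$
with $I_k=\infty$ if the weak derivatives do not exist.

\begin{lemma}
\label{lem.fisher}
If a state satisfies $\mathcal I:=\liminf_kI_k/|Q_k|<\infty$, then it satisfies \textup{(H2)}.
\end{lemma}

\begin{proof}
Let $F(x,\eta)$ be a finite sum of $\R^d$-valued functions $\one_{[0,1)^d}(q)\psi(x)g(\eta)$, where $\psi\in C_c^\infty(\R^{2d};\R^d)$ and $g$ is bounded and depends only on a bounded region. Sum those lattice translates of $F$ that depend only on the configuration in $Q_k$. Their number is $n_k\sim|Q_k|$, and they have disjoint supports in $q$. Integration by parts against $p_{k,N}$ and the Cauchy-Schwarz inequality give
$$
n_k\Big|\int\operatorname{div}_vF\,d\CC_1\Big|\leq I_k^{1/2}\Big(n_k\int|F|^2\,d\CC_1\Big)^{1/2}\,.
$$
Hence $|\int\operatorname{div}_vF\,d\CC_1|\leq\mathcal I^{1/2}\|F\|_{L^2(\CC_1)}$. The Riesz representation theorem provides $\xi$ for $q\in[0,1)^d$, and we extend it by lattice translations. The identity in (H2) passes from local to general bounded $g$ by a monotone class argument.
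\end{proof}

\subsection{Gibbs fields with many-body potentials}
The next statement is a hard-sphere counterpart of the theorem of Gurevich and Suhov \cite{GS}, with no condition on the order or the range of the potential.

\begin{cor}
\label{cor.fields}
Let $h(x,\eta)$ be a Borel function which is of class $C^1$ in $v$. Assume that, for some constants $c,C>0$,
$$
h\geq c|v|^2-C\,,\qquad|\nabla_vh|\leq C(1+|v|)^C\,.
$$
Let $\nu$ be a stationary state such that $\CC_1(dx,d\eta)=\one_{A(\eta)}(q)\,e^{-h(x,\eta)}\,dx\,\nu(d\eta)$. Then $\nu$ is a mixture of Gibbs states, and $e^{-h(x,\eta)}=z(\eta)M_{\beta(\eta),u(\eta)}(v)$, $\CC_1$-almost everywhere.
\end{cor}

\begin{proof}
Iterating the formula for $\CC_1$ gives $\rho_k\leq\prod_je^{C-c|v_j|^2}$, which implies (H1). Integration by parts gives (H2) with $\xi=\nabla_vh$. Apply Theorem \ref{thm.main} and compare with \eqref{eq.gnzpi}.
\end{proof}

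For example, one may take $h(x,\eta)=\frac12|v|^2+\sum_SW(S\cup x)$, where $S$ runs over all finite subsets of $\eta$. It suffices that $W$ be Borel and $C^1$ in the velocities, and that $\sum_S\sup_v(|W|+|\nabla_vW|)(S\cup x)$ be uniformly bounded.

\appendix
\section{Proof of Proposition \ref{prop.temp}}
\label{app.dyn}

\emph{Proof of (i).} Let $H(t,q,v)$ be the indicator function of the open set $\{|v|>(1+|q|+|t|)^{1/8}\}$. After a collision, the pair needs a time at least $\varepsilon/|v_i-v_j|$ to open a gap $\varepsilon$. For small $\varepsilon$, no other collision of these two spheres intervenes. Summing over collisions and over both partners, we get
$$
\sum H(t,q_i,v_i^+)\leq\liminf_{\varepsilon\to0}\frac1\varepsilon\int\sum_{i\neq j}H(t,q_i,v_i)\,|v_i-v_j|\,\one_{\{|q_i-q_j|<1+\varepsilon\}}\,dt\,.
$$
By Fatou's lemma, stationarity and (H1), the expectation is at most $C_m\int H(1+|v|)^{-m}\,dt\,dq\,dv$ for every $m$. This is finite for large $m$. Similarly, $\sum_{t\in\Z}\sum_iH(t,q_i(t),v_i(t))$ has finite expectation.

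Thus, almost surely, the bound in (T1) holds with a random constant at integer times and just after collisions. Any point $(t,q,v)$ of a path is reached from such a point by a free flight of duration at most $1$. Hence $|v|\leq C(2+|q|+|t|+|v|)^{1/8}$, and (T1) follows with a larger constant.

Let $n=4d+12$. Consider the times $t\in R^{-1/2}\Z\cap[-R,R]$, and the sequences of $n$ distinct spheres in $B_{2R}$ with consecutive distances at most $1+2R^{-1/4}$. By (H1), the expected total number of such sequences at these times is at most
$$
CR^{3/2}R^dR^{-(n-1)/4}=CR^{-5/4}\,.
$$
By the Borel-Cantelli lemma, there are none for large integers $R$. By (T1), a sphere which is in $B_R$ at a time in $[-R,R]$ moves by $O(R^{-3/8})$ in a time $R^{-1/2}$. An $R$-chain at any such time would therefore give one of the above sequences at a neighbouring grid time. This proves (T2).

\medskip
\emph{Clusters.} Consider a tempered trajectory, a large integer $R$ and a time $|s|\leq R/2$. Put $\delta=R^{-1/2}$. Link two centres in $B_R$ if their distance at time $s$ is at most $1+R^{-1/4}$, and call the connected components \emph{clusters}. By (T2), clusters have diameter at most $2n$. By (T1), during $[s-\delta,s+\delta]$ the centres in $B_R$ move by $O(R^{-3/8})$, and the other centres do not enter $B_{R-1}$. Consequently, \emph{a cluster which meets $B_{R/2}$ has no contact with any other sphere during this time interval.}

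\medskip
\emph{Proof of (ii).} Take two tempered trajectories, with common constants. Suppose that their configurations at time $s$ agree in $B_\rho$, where $\rho\leq R/2$. The clusters meeting $B_{\rho-2n-2}$ are the same for both. Each of them evolves as an isolated finite system, and such an evolution is unique in both directions of time. So the configurations agree in $B_{\rho-2n-3}$ throughout $[s-\delta,s+\delta]$. Start at an endpoint with $\rho=R/2$. The interval is covered in $O(R^{1/2})$ steps, so for large $R$ the configurations agree in $B_{R/4}$ at all times. Let $R\to\infty$.

\medskip
\emph{Proof of (iii).} Use the clusters defined with $8R$ in place of $R$, and let $\delta=(8R)^{-1/2}$. Consider a path of length at most $\delta$ starting at $(i,s)$, where $\max(|q_i(s)|,|s|)\leq2R$. It visits only spheres of the cluster of $i$ at time $s$, so it stays within distance $2n+2$ of $q_i(s)$. A path which crosses $B_{2R}\setminus B_R$ while $|t|<2R$ therefore has length at least $\big(R/(2n+2)-1\big)\delta$. A path which goes from $|t|\leq R$ to $|t|\geq2R$ has length at least $R$. \qed

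\section{Proof of Lemma \ref{lem.geo}}
\label{app.geo}

\emph{A dilation with compact support.} Fix $r>0$ and $\lambda>1$. Let $\gamma$ be the continuous function which equals $1$ on $[0,\frac14]$, vanishes on $[\frac12,\infty)$, and is affine in between. For a large integer $R$, put
$$
W(y)=(\lambda-1)\min(|y|,r)\,\gamma(|y|/R)\,\frac y{|y|}\,,\qquad W(0)=0\,.
$$
Then $|W|\leq\lambda r$. On $B_{R/4}$, the field $W$ is the gradient of a convex function, so $y\mapsto y+sW(y)$ does not decrease distances there for $s\geq0$. Outside $B_{R/16}$ we have $|\nabla W|\leq C/R$, where $C$ depends only on $r$ and $\lambda$.

Divide the centres of $\eta$ in $B_R$ into clusters, as in Appendix \ref{app.dyn}. Call a cluster \emph{far} if it is not contained in $B_{R/8}$, and choose one centre $y_0$ in each far cluster. For $0\leq s\leq1$, translate each far cluster by $sW(y_0)$, and translate each remaining centre $y\in B_{R/8}$ by $sW(y)$. Clusters have diameter at most $2n$, so the centres outside $B_{3R/4}$ do not move. For large $R$, the motion is admissible in $B_R$, as we now check for two centres in $B_R$.
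\begin{itemize}
\item If neither belongs to a far cluster, their distance does not decrease.
\item If they belong to the same far cluster, their distance is constant.
\item Otherwise they belong to different clusters, one of which is far, and their distance exceeds $1+R^{-1/4}$. There is nothing to prove if it exceeds $1+2\lambda r$. If it does not, the two displacements are values of $sW$ at points outside $B_{R/10}$ at bounded distance from each other. They differ by $O(1/R)$, which is less than $R^{-1/4}$.
\end{itemize}
At time $s=1$, the centres that were in $B_r$ have been multiplied by $\lambda$, and all the others lie outside $B_{\lambda r}$.

\medskip
\emph{Proof of (i).} Choose $r$ so small that $B_r$ contains no centre, and choose $\lambda$ with $\lambda r\geq6$.

\medskip
\emph{Proof of (ii).} Take $\lambda=3$, and choose $r$ such that $q,q'\in B_{r-2}$. Moving the additional centre by $sW$ gives admissible motions of $\eta\cup\{q\}$ and of $\eta\cup\{q'\}$, which agree on $\eta$. At the end of these motions, the centres of $\eta$ that came from $B_r$ are at distance greater than $3$ from each other and from $3q$ and $3q'$. The other centres lie outside $B_{3r}$.

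The segment from $3q$ to $3q'$ lies in $B_{3r-6}$. Whenever it enters the ball of radius $5/4$ about a centre, replace that part of it by an arc on the boundary of the ball. This is possible because $d\geq2$ and the balls concerned are disjoint. The resulting path stays at distance greater than $1$ from all centres. Move the additional centre along this path, and then run the motion of $\eta\cup\{q'\}$ backwards. \qed

\begin{thebibliography}{99}

\bibitem{AGGL} M.~Aizenman, G.~Gallavotti, S.~Goldstein and J.~L.~Lebowitz, Stability and equilibrium states of infinite classical systems, \emph{Comm. Math. Phys.} 48 (1976), 1--14.

\bibitem{AGGLM} M.~Aizenman, S.~Goldstein, C.~Gruber, J.~L.~Lebowitz and P.~Martin, On the equivalence between KMS-states and equilibrium states for classical systems, \emph{Comm. Math. Phys.} 53 (1977), 209--220.

\bibitem{Al} R.~Alexander, Time evolution for infinitely many hard spheres, \emph{Comm. Math. Phys.} 49 (1976), 217--232.

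\bibitem{AS} Z.~Ammari and V.~Sohinger, Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs, \emph{Rev. Mat. Iberoam.} 39 (2023), 29--90.

\bibitem{CS} N.~Chernov and N.~Sim\'anyi, Flow-invariant hypersurfaces in semi-dispersing billiards, \emph{Ann. Henri Poincar\'e} 8 (2007), 475--483.

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{DSS} R.~L.~Dobrushin, Ya.~G.~Sinai and Yu.~M.~Sukhov, Dynamical systems of statistical mechanics, in \emph{Dynamical Systems II}, Encyclopaedia Math. Sci. 2, Springer, 1989.

\bibitem{ES} G.~L.~Eyink and H.~Spohn, Space-time invariant states of the ideal gas with finite number, energy, and entropy density, in \emph{On Klauder's Path: A Field Trip}, World Scientific, 1994.

\bibitem{FFL} J.~Fritz, T.~Funaki and J.~L.~Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994), 211--236.

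\bibitem{GV} G.~Gallavotti and E.~Verboven, On the classical KMS boundary condition, \emph{Nuovo Cimento B} 28 (1975), 274--286.

\bibitem{GeSi} G.~Genovese and S.~Simonella, On the stationary BBGKY hierarchy for equilibrium states, \emph{J. Stat. Phys.} 148 (2012), 89--112.

\bibitem{Ge} H.-O.~Georgii, Canonical and grand canonical Gibbs states for continuum systems, \emph{Comm. Math. Phys.} 48 (1976), 31--51.

\bibitem{GS} B.~M.~Gurevich and Yu.~M.~Suhov, Stationary solutions of the Bogoliubov hierarchy equations in classical statistical mechanics 1--4, \emph{Comm. Math. Phys.} 49 (1976), 54 (1977), 56 (1977) and 84 (1982).

\bibitem{Ke} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LO} C.~Liverani and S.~Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, \emph{Probab. Theory Related Fields} 106 (1996), 401--445.

\bibitem{LW} C.~Liverani and M.~P.~Wojtkowski, Ergodicity in Hamiltonian systems, \emph{Dynamics Reported} 4 (1995), 130--202.

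\bibitem{NZ} X.~X.~Nguyen and H.~Zessin, Integral and differential characterizations of the Gibbs process, \emph{Math. Nachr.} 88 (1979), 105--115.

\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan and H.-T.~Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993), 523--560.

\bibitem{PS} M.~Pulvirenti and S.~Simonella, Some considerations on the fluid-dynamical limit of particle systems, arXiv:2609.18550.

\bibitem{Ri} T.~Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, \emph{Comm. Math. Phys.} 274 (2007), 81--122.

\bibitem{Sim} N.~Sim\'anyi, Singularities and non-hyperbolic manifolds do not coincide, \emph{Nonlinearity} 26 (2013), 1703--1717.

\bibitem{Si} Ya.~G.~Sinai, Dynamical systems with elastic reflections, \emph{Russian Math. Surveys} 25 (1970), 137--189.

\bibitem{SC} Ya.~G.~Sinai and N.~I.~Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, \emph{Russian Math. Surveys} 42 (1987), 181--207.

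\bibitem{Sp} H.~Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\end{thebibliography}

\end{document}
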